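# Zeros of complex polynomials under repeated differentiation and heat flow: a minimax profile and universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the zeros of polynomials $P_n$ of degree $n$ have a limiting distribution $\mu$ on $\mathbb C$. We give a minimax formula for the limiting zero distribution after $tn$ derivatives, or after the heat flow for any complex time. The formula holds almost surely for i.i.d. roots with an arbitrary law $\mu$. It holds for every deterministic sequence if $\mu$ is singular with respect to length on every $C^1$ arc, for example if $\mu$ has a planar density. This proves the universality conjecture for repeated differentiation and extends it beyond rotational symmetry. We also prove the additive heat flow conjecture of Hall and Ho for random matrices.

## 1. Introduction

### 1.1 The problem and previous results

How does the limiting zero distribution of a sequence of polynomials evolve under $\partial^{\lfloor tn\rfloor}$ or $\exp(-\frac{\tau}{2n}\partial^2)$? For real roots and real positive time, the answer is given by free convolution; see [HK, JKM, J]. For complex roots, the best results we know are the following.

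* **Independent roots.** For rotationally invariant $\mu$, the limit under differentiation was predicted by O'Rourke–Steinerberger [OS] and Hoskins–Kabluchko [HK]. O'Rourke [O] proved convergence in probability under a logarithmic moment condition, and Jalowy [J] proved almost sure convergence under a stronger one. Jalowy also treated the heat flow for small times when the Cauchy transform is Lipschitz, and further cases in which a self-consistent equation has a unique solution. Zhu [Z] treated $o(n)$ derivatives for arbitrary $\mu$. For general $\mu$ and positive time, the existence of a limit was open.
* **Arbitrary sequences.** The *universality conjecture*, as stated by Hall and Perales [HP], says that the prediction of [OS] holds for every sequence whose limit $\mu$ is compactly supported, rotationally invariant and, for example, absolutely continuous. It was known for certain polynomials $p(w^m)$, by work of Galligo, Najnudel and Vu and of Hall and Perales [NV, HP]. Other solved families are polynomials with independent coefficients [FY, HHJK] and powers of a fixed polynomial, treated by saddle point methods [BHS, HJK].
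* **Random matrices.** Hall and Ho [HH, Conjecture 2.3] conjectured that the heat flow acts on the characteristic polynomial of $X_n+Z_n$, with $Z_n$ elliptic Gaussian, as a change in the covariance of $Z_n$. Assiotis [A] proved two families of cases. In one, $X_n$ is a scalar plus an elliptic Gaussian matrix and the total covariances are nondegenerate. In the other, $X_n$ and the target matrix are Hermitian up to an affine map.

### 1.2 The minimax profile

Write $\langle w\rangle=(1+|w|^2)^{1/2}$, and let $\Delta$ be $(2\pi)^{-1}$ times the Laplacian. Throughout, $P_n$ has zeros $x_1,\dots,x_n$, which may depend on $n$, and $\frac1n\sum\delta_{x_i}$ converges weakly to a probability measure $\mu$ on $\mathbb C$. We normalize
$$P_n(w)=\prod_{i=1}^n\frac{w-x_i}{\langle x_i\rangle},\qquad U(w)=\int\log\frac{|w-x|}{\langle x\rangle}\,d\mu(x).$$
With no moment assumption, $|P_n(w)|\le\langle w\rangle^n$, $\Delta U=\mu$, and $\frac1n\log|P_n|\to U$ in $L^1_{\rm loc}$.

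We study $Q_n=T_nP_n$ in two cases.

**(D)** $T_nf=f^{(k_n)}/k_n!$, where $k_n/n\to t\in[0,1)$. Put $\psi(\zeta)=-t\log|\zeta|$ and $d=1-t$. Let $\Gamma_z$ be the set of closed polygonal paths in $\mathbb C\setminus\{z\}$ with nonzero winding number about $z$.

**(H)** $T_n=\exp(-\frac{\tau}{2n}\partial^2)$, where $\tau\in\mathbb C\setminus\{0\}$. Put $\psi(\zeta)=\operatorname{Re}\frac{\zeta^2}{2\tau}$ and $d=1$. Let $\Gamma_z$ be the set of polygonal paths that come from infinity along one end of the line $i\sqrt\tau\,\mathbb R$ and leave along the other.

In both cases define
$$V(z)=\inf_{\gamma\in\Gamma_z}\ \max_{w\in\gamma}\ \big[U(w)+\psi(w-z)\big].\tag{1}$$
We say that $(P_n)$ **follows the flow** if $\frac1n\log|Q_n|\to V$ in $L^1_{\rm loc}(\mathbb C)$ and the empirical zero distribution of $Q_n$ converges weakly to $d^{-1}\Delta V$.

### 1.3 Results

**Theorem 1 (independent roots).** For every probability measure $\mu$ on $\mathbb C$, the function $V$ is subharmonic and $\Delta V$ has mass $d$. If $x_1,x_2,\dots$ are i.i.d. with law $\mu$, then $(P_n)$ follows the flow almost surely, in both cases (D) and (H).

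**Theorem 2 (universality).** Suppose that
$$\mu|_\Sigma\ \text{ is singular with respect to arc length, for every } C^1 \text{ arc }\Sigma.\tag{$*$}$$
Then every sequence $(P_n)$ with limiting zero distribution $\mu$ follows the flow, in both cases (D) and (H).

Condition $(*)$ holds for measures with a planar density, for measures carried by sets of zero length, and for mixtures of these. It cannot be dropped, as $w^n-1$ shows.

For the third theorem, let $H_n,H_n'$ be independent GUE matrices with entries of variance $1/n$. For $\kappa=|\kappa|e^{2i\theta}$ with $|\kappa|\le1$, put
$$Z_n(\kappa)=e^{i\theta}\Big(\sqrt{\tfrac{1+|\kappa|}2}\,H_n+i\sqrt{\tfrac{1-|\kappa|}2}\,H_n'\Big).$$
Let $\mathbf z_\kappa$ be its limit in $*$-moments. Other total variances reduce to this one by scaling.

**Theorem 3 (additive heat flow conjecture).** Let $(X_n)$ be $n\times n$ matrices, independent of the Gaussian matrices, that converge almost surely in $*$-moments to an element $\mathbf x$ of a tracial von Neumann algebra. Let $|\kappa_0|,|\kappa_1|\le1$. Almost surely, the empirical zero distribution of
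$$\exp\Big(-\frac{\kappa_1-\kappa_0}{2n}\partial_w^2\Big)\det\big(w-X_n-Z_n(\kappa_0)\big)$$
and the empirical eigenvalue distribution of $X_n+Z_n(\kappa_1)$ both converge to the Brown measure of $\mathbf x+\mathbf z_{\kappa_1}$, where the two summands are $*$-free.

Formula (1) reduces to the conjectured transport formulas in the settings where those were proposed.

**Corollary 4.**

(a) In case (D), let $t>0$ and let $\mu$ be rotationally invariant with radial quantile function $q$. Then $d^{-1}\Delta V$ is rotationally invariant, and its radial part is the law of $q(\alpha)(1-t/\alpha)$ with $\alpha$ uniform on $(t,1)$. If $\mu$ charges no circle $|x|=R>0$, this is the limit for every sequence $(P_n)$ and every $t$. For compactly supported $\mu$, that condition is also necessary.

(b) In case (H), suppose that $G(w)=\int(w-x)^{-1}d\mu(x)$ is $L$-Lipschitz and $|\tau|L<1$. Then, for every sequence $(P_n)$, the limit is the push-forward of $\mu$ under $w\mapsto w+\tau G(w)$.

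Part (a) settles the universality conjecture of [HP] with the optimal hypothesis. Part (b) removes the independence and moment assumptions from [J, Theorem 1.1]. We do not treat the multiplicative conjecture of [HH].

### 1.4 Method

We start from the idea of Jalowy, Kabluchko and Marynych [JKM]: zeros are encoded by the exponential profile of the coefficients, and this profile is computed by exponential tilting. For nonpositive roots the profile is the Legendre transform $\inf_{r>0}[U(r)-t\log r]$.

In case (D), $Q_n(z)$ is the $k_n$-th Taylor coefficient of $P_n$ at $z$, so we need the profile at every centre $z$. We tilt in the same way, but optimize over all contours instead of circles. For nonpositive roots, $V(0)$ is exactly the Legendre transform above.

The main difficulty is the lower bound. In [JKM] it comes from positivity and a local limit theorem, which are unavailable here. We split the tilted polynomial as $A_n+B_n$ and pass to subharmonic limits $a,b$, in the spirit of Eremenko and Sodin [ES]. If $\min(a,b)$ is subharmonic, Liouville's theorem gives the lower bound. Bishop's theorem on harmonic measure shows that this can fail only if $(*)$ fails. For the random models, an anti-concentration estimate excludes the remaining case. That estimate compares $P_n$ with polynomials obtained by deleting roots; deletion of one root is also central in [J].

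## 2. Tools from potential theory

We allow the subharmonic function $-\infty$. Convergence of subharmonic functions means convergence in $L^1_{\rm loc}$, or locally uniform convergence to $-\infty$. Write $p_\sigma(w)=\int\log|w-x|\,d\sigma(x)$, and let $\mathcal H^1$ denote length. We use the following known facts.

**(P1)** A sequence of subharmonic functions on a domain that is locally uniformly bounded above has a convergent subsequence. If $f_n\to f$, then $\limsup\max_K(f_n+h)\le\max_K(f+h)$ for compact $K$ and continuous $h$ [Hö, Theorem 4.1.9].

**(P2)** Every point where a subharmonic function is finite is a Lebesgue point. An inequality that holds a.e. between subharmonic functions holds everywhere.

**(P3)** If $f$ is subharmonic and $f(w)>\lambda$, then $f>\lambda$ on some arbitrarily small circles centred at $w$. This is Beurling's criterion for thinness [R, §5.4].

**(P4)** Let $O$ be a bounded open set, and let $\omega_x$ be harmonic measure at $x$ for the component containing $x$. Then $p_{\omega_x}\ge\log|\cdot-x|$, with equality on $\mathbb C\setminus O$ outside a polar set independent of $x$ [ST, §II.4]. Also, let $\nu$ be a compactly supported signed measure of total mass zero such that $|\nu|$ has finite energy. If $\int p_\nu\,d\nu=0$, then $\nu=0$ [ST, Lemma I.1.8].

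**(P5) Bishop's two-phase theorem** ([B]; see also [AMTV, Theorem 1.1] and the remark there on the planar case). Let $O_1,O_2$ be disjoint bounded plane domains whose harmonic measures $\omega_1,\omega_2$ are mutually absolutely continuous on a Borel set $E_0\subset\partial O_1\cap\partial O_2$. Then $E_0$ contains a $1$-rectifiable set $E_1$ with $\omega_1(E_0\setminus E_1)=0$, on which $\omega_1$ and $\mathcal H^1$ are mutually absolutely continuous.

We also need Kato's inequality: for subharmonic $f\not\equiv-\infty$ and $c\in\mathbb R$,
$$\Delta\max(f,c)\ \ge\ (\Delta f)|_{\{f\ge c\}}.\tag{2}$$
To prove it, take $c=0$. Let $\chi$ be smooth, convex and nondecreasing, with $\chi'=1$ on $[-\delta,\infty)$ and $|\chi(x)-x_+|\le2\delta$. Let $f_\epsilon=f*\eta_\epsilon$ be a standard mollification. For a test function $\xi\ge0$,
$$\int\chi(f_\epsilon)\,\Delta\xi\ \ge\ \int\eta_\epsilon*\big(\xi\chi'(f_\epsilon)\big)\,d\Delta f.$$
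If $f(w)\ge0$, then $f_\epsilon\ge-\delta$ on the disc $D(w,\epsilon)$ for small $\epsilon$, by (P2). Apply Fatou's lemma, then let $\delta\to0$.

Finally, for a $C^1$ arc $\Sigma$ and a Radon measure $\sigma$, let $\Theta[\sigma]$ be the density of the absolutely continuous part of $\sigma$ with respect to $\mathcal H^1|_\Sigma$. Besicovitch's differentiation theorem gives, for $\mathcal H^1$-a.e. $x\in\Sigma$,
$$r^{-1}\sigma(x+r\,\cdot)\ \longrightarrow\ \Theta[\sigma](x)\,\mathcal H^1|_{L_x}\quad\text{vaguely as }r\to0.\tag{3}$$
Here $L_x$ is the line through $0$ parallel to the tangent of $\Sigma$ at $x$.

## 3. The minimum of two subharmonic functions

**Lemma 5.** Let $a$, $b$ and $\varphi\not\equiv-\infty$ be subharmonic on a domain $\Omega$, and suppose that each is at most the maximum of the other two. Let $c\in\mathbb R$, and suppose that
$$m=\max(\min(a,b),c)$$
is not subharmonic. Then there are a $C^1$ arc $\Sigma$ and a compact set $E\subset\Sigma\cap\Omega$ of positive length such that $a>c$ on $E$ and
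$$\Theta[\Delta\varphi]>\Theta[\Delta\max(a,c)]\qquad\mathcal H^1\text{-a.e. on }E.\tag{4}$$

*Proof.* Put $\tilde a=\max(a,c)$ and $\tilde b=\max(b,c)$. Then $m=\min(\tilde a,\tilde b)$ is upper semicontinuous and locally bounded, and all points are Lebesgue points of $m$.

**Step 1: an obstacle problem.** The sub-mean inequality for $m$ fails on some disc $D=D(w_0,r_0)$ with $\overline D\subset\Omega$. Hence there is a function $h$, continuous on $\overline D$ and harmonic in $D$, with $h>m$ on $\partial D$ and $h(w_0)<m(w_0)$. In particular $h>c$, and $\{m\ge h\}$ is a compact subset of $D$.

Let $s$ be the least superharmonic majorant of $\max(m,h)$ on $D$. It exists because the lower regularization of the infimum of all such majorants is superharmonic and is a majorant a.e., hence everywhere by averaging.

The minimum principle gives $s>h$. Also $s\le h+C(r_0^2-|w-w_0|^2)$ for large $C$, so $s-h\to0$ at $\partial D$. Therefore $\rho=-\Delta s$ is a nonzero positive measure. Let $K$ be its support.

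If $s(w)>m(w)$, then by semicontinuity a constant separates $s$ from $\max(m,h)$ near $w$. Poisson modification and minimality show that $s$ is harmonic near $w$. Thus $K$ is compact and
$$\min(a,b)=s>c\quad\text{on }K.$$

The functions $u_1=(\tilde a-s)_+$ and $u_2=(\tilde b-s)_+$ are bounded and subharmonic on $D$. Since $s\ge m$, we have $u_1u_2=0$. Where $u_1>0$ we have $a>s\ge b$, and hence $\varphi=a$. The symmetric statement holds for $u_2$. Together with $\varphi\le\max(a,b)$, this gives
$$u_1+u_2=(\varphi-s)_+.\tag{5}$$
By (2),
$$\Delta u_1\ge(\Delta\tilde a)|_K+\rho,\qquad\Delta u_2\ge\rho.\tag{6}$$

**Step 2: two disjoint open sets.** If $u_1(w)>0$, then by (P3) $u_2$ vanishes on a small circle about $w$. By the maximum principle it vanishes near $w$. The same holds with the indices exchanged. Define
$$\Omega_1=\{w\in D:\operatorname{dist}(w,\{u_1>0\})<\operatorname{dist}(w,\{u_2>0\})\},$$
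and define $\Omega_2$ symmetrically. These sets are open and disjoint, and $u_i=0$ off $\Omega_i$.

By (6), each point of $K$ is at distance zero from both $\{u_1>0\}$ and $\{u_2>0\}$. So $K$ misses $\Omega_1\cup\Omega_2$. By (5) and upper semicontinuity,
$$u_1=u_2=\varphi-s=0\quad\text{on }K.\tag{7}$$

**Step 3: comparison with harmonic measure.** Take $\chi\in C_c^\infty(D)$ equal to $1$ near $K$, and put $f=\chi u_1$. Since $u_1$ is bounded and $\nabla u_1\in L^{3/2}_{\rm loc}$, the measure $|\Delta f|$ has a locally bounded potential. We have $f=p_{\Delta f}$ a.e., hence everywhere by (P2).

Using the harmonic measures of $\Omega_1$, put
$$\alpha=(\Delta f)|_{\Omega_1},\qquad\hat\alpha=\int\omega_x\,d\alpha(x),\qquad\nu=\Delta f-\alpha+\hat\alpha.$$
The measure $\nu$ has mass zero and is carried by $\overline D\setminus\Omega_1$. By (P4), $|\nu|$ has a locally bounded potential, so it has finite energy and charges no polar set. Again by (P4), $p_\nu=f=0$ off $\Omega_1$, except on a polar set. Hence $\int p_\nu\,d\nu=0$, and $\nu=0$.

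It follows that $\rho\le(\Delta u_1)|_K=-\hat\alpha|_K$. So $\rho$ vanishes on every set that is null for the harmonic measures of all components of $\Omega_1$. The same is true for $\Omega_2$.

There are only countably many components. By the Radon–Nikodym theorem, we can therefore find components $O_i\subset\Omega_i$ and a Borel set $E_0\subset K\cap\partial O_1\cap\partial O_2$ with $\rho(E_0)>0$, on which $\rho$ and both harmonic measures are mutually absolutely continuous. By (P5), $E_0$ contains a compact subset $E$ of a $C^1$ arc $\Sigma$ such that $\mathcal H^1(E)>0$ and $\Theta[\rho]>0$ a.e. on $E$.

**Step 4: blow-up.** Fix $x\in E$ such that $\Theta[\rho](x)>0$, (3) holds at $x$ for $\Delta u_1,\Delta u_2,\Delta\varphi$ and $\rho$, and the inequalities (6) hold for the densities at $x$. Almost every point of $E$ qualifies.

By (7) and Jensen's formula, the mean of $u_i$ on $\partial D(x,r)$ is $O(r)$. Since $u_i\ge0$, this gives $u_i(x+\zeta)\le C|\zeta|$ for small $\zeta$. By (5), such a bound also holds for $\varphi-s$. The subharmonic functions
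$$r^{-1}u_1(x+r\zeta),\qquad r^{-1}u_2(x+r\zeta),\qquad r^{-1}(\varphi-s)(x+r\zeta)$$
thus vanish at $0$ and are locally uniformly bounded above. Along a sequence $r\to0$ they converge to subharmonic functions $g_1,g_2,g\not\equiv-\infty$ on $\mathbb C$. Almost everywhere, $g_i\ge0$, $g_1g_2=0$ and $g_+=g_1+g_2$.

By (3) and (6), each $g_i$ is harmonic off $L_x$ and is not identically zero. On each side of $L_x$ it is either positive or identically zero. So $g_1$ and $g_2$ are positive on opposite sides, and consequently $g=g_1+g_2$. Taking Laplacians and using (6), we obtain at $x$
$$\Theta[\Delta\varphi]+\Theta[\rho]=\Theta[\Delta u_1]+\Theta[\Delta u_2]\ \ge\ \Theta[\Delta\tilde a]+2\Theta[\rho].$$
This proves (4). ∎

## 4. A criterion for following the flow

In this section we assume $\tau>0$ in case (H), which can be arranged by a rotation. Put
$$\mathcal K_n(\zeta)=\zeta^{-k_n-1}\ \text{ in case (D)},\qquad\mathcal K_n(\zeta)=\sqrt{2\pi n/\tau}\;e^{n\zeta^2/2\tau}\ \text{ in case (H)}.$$

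### 4.1 Elementary bounds

In case (H), $Q_n(z)=\mathbb E\,P_n(z+i\sqrt{\tau/n}\,\xi)$ with $\xi$ standard normal. This formula, or Cauchy's estimate in case (D), gives
$$|Q_n(z)|\le e^{Cn}(1+|z|)^n.\tag{8}$$
So (P1) applies to $\frac1n\log|Q_n|$.

**Lemma 6.** Every subsequential limit $v$ of $\frac1n\log|Q_n|$ satisfies $v\le V$. As $R\to\infty$, the mean of $V$ over $|z|=R$ is at least $(d-o(1))\log R$.

*Proof.* For $\gamma\in\Gamma_z$, the integral $\frac1{2\pi i}\int_\gamma P_n(w)\mathcal K_n(w-z)\,dw$ is a fixed nonzero integer multiple of $Q_n(z)$. Apply (P1) on $\gamma$, using $|P_n|\le\langle w\rangle^n$ on the tails in case (H). This gives $\limsup\frac1n\log|Q_n(z)|\le V(z)$, so $v\le V$ a.e. For a fixed contour, the maximum in (1) is continuous in $z$. Hence $V$ is upper semicontinuous, and $v\le V$ everywhere.

Let $\bar U(r)=\int\log\frac{\max(r,|x|)}{\langle x\rangle}\,d\mu(x)$ be the circular mean of $U$. Its right derivative with respect to $\log r$ is $\mu(|x|\le r)$, which tends to $1$. Since $|re^{i\theta}-x|\ge\max(r,|x|)\,|\sin(\theta-\arg x)|$,
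$$U(re^{i\theta})\ge\bar U(r)+\int\log|\sin(\theta-\arg x)|\,d\mu(x).\tag{9}$$
The last integral has mean $-\log2$ in $\theta$.

In case (D), every contour for $z=Re^{i\theta}$ meets the ray $\{re^{i\theta}:r>R\}$. For large $R$, the function $\bar U(r)-t\log r$ is increasing on $[R,\infty)$. So the mean of $V$ is at least $\bar U(R)-t\log R-\log2$.

In case (H), every contour meets $z+\mathbb R$. For real $y$,
$$|z-x|\le|z+y-x|\,(1+|y|)\max\big(1,|\operatorname{Im}(z-x)|^{-1}\big).$$
Hence $V(z)\ge U(z)-C-\int\log^+|\operatorname{Im}(z-x)|^{-1}d\mu(x)$. For $R\ge1$, the mean of the right side is at least $\bar U(R)-C'$. ∎

### 4.2 Splitting the tilted polynomial

Fix $z$ and write $\zeta=w-z$. In case (D), let $\Omega=\mathbb C\setminus\{z\}$. For a polynomial $f=\sum f_j\zeta^j$, put
$$A[f]=\sum_{j\le k_n}f_j\zeta^{j-k_n-1},\qquad B[f]=\sum_{j>k_n}f_j\zeta^{j-k_n-1}.$$
In case (H), let $\Omega=\mathbb C$ and put
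$$A[f](w)=\frac n\tau\int_{-\infty}^0(T_nf)(z+y)\,e^{n(2\zeta y-y^2)/2\tau}\,dy.$$
Let $B[f]$ be the same expression with the integral taken over $(0,\infty)$.

In both cases these functions are holomorphic on $\Omega$, and
$$A[f]+B[f]=f(w)\,\mathcal K_n(w-z),\tag{10}$$
$$A[(\cdot-x)f](w)=(w-x)A[f](w)-T_nf(z).\tag{11}$$
In case (D) both identities are immediate. In case (H), (10) is the heat kernel formula for $T_n^{-1}$. For (11), it suffices by linearity to take $x=w$. Since $T_n[(\cdot-w)f]=(\cdot-w-\frac\tau n\partial)T_nf$, the integrand, including the factor $n/\tau$, is then the $y$-derivative of $-(T_nf)(z+y)\,e^{n(2\zeta y-y^2)/2\tau}$.

### 4.3 The lower bound

For $I\subset\{1,\dots,n\}$ and $N\in\mathbb N$, put
$$P_{n,I}(w)=\frac{P_n(w)}{\prod_{i\in I}(w-x_i)},\qquad F_N=\{x:\ \mu(D(x,r))\le Nr\text{ for all }r>0\}.$$
The set $F_N$ is closed.

**Definition.** The sequence $(P_n)$ is *stable at $z$* if for every $N$ there are sets $J_n\subset\{1,\dots,n\}$ with the following two properties.

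1. The measures $\frac1n\sum_{i\in J_n}\delta_{x_i}$ converge weakly to a measure that dominates $\mu|_{F_N}$.
2. For every $\delta>0$ there is $\epsilon>0$ such that, for all large $n$,
$$|T_nP_{n,I}(z)|\le e^{\delta n}|Q_n(z)|\qquad\text{for all }I\subset J_n\text{ with }|I|\le\epsilon n.\tag{12}$$

**Proposition 7.** Let $v$ be a subsequential limit of $\frac1n\log|Q_n|$, and let $z\in\mathbb C$. If $\mu$ satisfies $(*)$, or if $(P_n)$ is stable at $z$, then $V(z)\le v(z)$.

*Proof.* Take real numbers $v(z)<c_0<c<\lambda$. We show that $V(z)\le\lambda$, passing to further subsequences as needed. By upper semicontinuity and (P1), there is $r>0$ such that
$$|Q_n|\le e^{nc_0}\quad\text{on }\overline{D(z,r)}\text{ for large }n.\tag{13}$$

Put $A_n=A[P_n]$ and $B_n=B[P_n]$. The Taylor coefficients of $P_n$ at $z$ are at most $e^{Cn}$ in modulus. Together with (8), this shows that $\frac1n\log|A_n|$ and $\frac1n\log|B_n|$ are locally uniformly bounded above on $\Omega$. Let $a,b$ be subsequential limits, and put
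$$\varphi(w)=U(w)+\psi(w-z),\qquad m=\max(\min(a,b),c).$$
Then $\Delta\varphi=\mu$ on $\Omega$. By (10) and (P2), each of $a,b,\varphi$ is at most the maximum of the other two.

**Step 1: $m$ is subharmonic.** Suppose not, and take $E$ from Lemma 5. Then $\Theta[\mu]>0$ on a set of positive length, which contradicts $(*)$.

Assume instead stability at $z$. By (3), almost every point of $E$ lies in some $F_N$. Choose $N$ and $x\in E\cap F_N$ such that every neighbourhood of $x$ meets $E\cap F_N$ in positive length. Take $0<\delta<c-c_0$ and the corresponding $\epsilon$. Let $D'=D(x,r')\subset\Omega$, with $r'\le\frac12$ and $Nr'<\epsilon$.

For large $n$, the set $I=\{i\in J_n:x_i\in D'\}$ has at most $\epsilon n$ elements. Let $I_l$ consist of its first $l$ elements. Iterating (11) gives
$$A_n(w)=A[P_{n,I}](w)\prod_{i\in I}(w-x_i)\ -\ \sum_{l=1}^{|I|}T_nP_{n,I_l}(z)\prod_{i\in I_{l-1}}(w-x_i).$$
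Call the first term on the right $\hat A_n$. By (12) and (13), $|A_n-\hat A_n|\le e^{nc}$ on $D'$ for large $n$. So a subsequential limit $\hat a$ of $\frac1n\log|\hat A_n|$ satisfies $\max(\hat a,c)=\max(a,c)$ on $D'$. In particular $\hat a>c$ on $E\cap D'$.

The function $\hat A_n$ vanishes at the points $x_i$, $i\in I$, counted with multiplicity. Hence $\Delta\hat a\ge\mu|_{F_N\cap D'}$. By (2),
$$\Delta\max(a,c)\ \ge\ \mu|_{E\cap F_N\cap D'}.$$
This contradicts (4).

**Step 2: $\min(a,b)\le c$ everywhere.** In case (D), the bound on the Taylor coefficients $f_j$ of $P_n$ shows that $a$ is bounded above on $|\zeta|>\frac12$ and that $b$ is bounded above on $0<|\zeta|<2$. Moreover,
$$Q_n(z+\zeta)=\sum_{j\ge0}\binom{k_n+j}{j}f_{k_n+j}\,\zeta^j.$$
So (13) gives $|f_{k_n+j}|\le e^{nc_0}r^{-j}$, and hence $b\le c_0$ on $0<|\zeta|<r/2$. Thus $m=c$ near $z$, and $m$ extends to a bounded subharmonic function on $\mathbb C$. By Liouville's theorem, $m\equiv c$.

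In case (H), (8) shows that $a$ is bounded above on $\operatorname{Re}\zeta>-1$ and that $b$ is bounded above on $\operatorname{Re}\zeta<1$. So $m$ is bounded, hence constant.

To find the constant, split the integral for $A_n$ at $y=-r$. For $\operatorname{Re}\zeta\ge2\tau$, the bounds (13) and (8) give
$$|A_n(w)|\le Cn\big(e^{nc_0}+e^{n(C-r\operatorname{Re}\zeta/\tau)}\big).$$
There is a symmetric bound for $B_n$. Hence, for some $R_0>|\operatorname{Re}z|$,
$$a\le c_0\ \text{ on }\operatorname{Re}\zeta\ge R_0,\qquad b\le c_0\ \text{ on }\operatorname{Re}\zeta\le-R_0.\tag{14}$$
Again $m\equiv c$.

**Step 3: construction of a contour.** By Step 2, the relatively closed sets $S_a=\{a\ge\lambda\}$ and $S_b=\{b\ge\lambda\}$ are disjoint, and their union is $\{\varphi\ge\lambda\}$. It suffices to find $\gamma\in\Gamma_z$ that avoids both.

In case (D), $a$ is bounded above near $\infty$, so it extends subharmonically to $\infty$. By (9) and $t<1$, we have $\varphi\to+\infty$ along some ray. Far out on this ray $b=\varphi>c$, and hence $a\le c$. By (P3), $a(\infty)\le c$.

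Thus $S_a\cup\{z\}$ is compact. It is disjoint from $S_b$, which is closed in $\mathbb C$ because $b\le c_0$ near $z$. The standard grid construction gives a polygonal cycle that avoids both sets and has winding number $1$ about $z$. One of its closed paths belongs to $\Gamma_z$.

In case (H), choose $R$ so large that $\varphi<\lambda$ whenever $|\operatorname{Re}\zeta|\le R_0$ and $|\operatorname{Im}w|\ge R$. Consider the boundary of the rectangle $|\operatorname{Re}\zeta|\le R_0$, $|\operatorname{Im}w|\le R$. By (14), its right part joins $-iR$ to $iR$ and avoids $S_a$. Its left part joins the same points and avoids $S_b$.

By Janiszewski's theorem, if neither of two disjoint closed subsets of the plane separates two given points, then their union does not separate them. So some polygonal path from $-iR$ to $iR$ avoids $S_a\cup S_b$. Adding the two vertical rays gives $\gamma$. ∎

**Proposition 8.** If $\mu$ satisfies $(*)$, or if $(P_n)$ is stable at almost every $z$, then $(P_n)$ follows the flow and $\Delta V$ has mass $d$.

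*Proof.* By Lemma 6 and Proposition 7, every subsequential limit $v$ equals $V$ a.e. By Lemma 6 and Jensen's formula, $v\not\equiv-\infty$ and $\Delta v(\mathbb C)\ge d$. Hence $\frac1n\log|Q_n|\to V$ in $L^1_{\rm loc}$, and $\frac1n\sum_{Q_n(z)=0}\delta_z\to\Delta V$ vaguely. The total masses on the left tend to $d$. So $\Delta V$ has mass $d$ and the convergence is weak. ∎

**This proves Theorem 2.**

## 5. Independent roots: proof of Theorem 1

Fix $z$ and $N$, and put $J_n=\{i\le n:x_i\in F_N\}$. The first stability condition holds almost surely by the law of large numbers.

For every $y\in\mathbb C$ and $r>0$ we have $\mu(F_N\cap D(y,r))\le2Nr$. Therefore
$$\sup_y\int_{F_N}|x-y|^{-1/2}\,d\mu(x)\le C_N<\infty.\tag{15}$$

Fix $I=\{i_1,\dots,i_j\}$. For $0\le l\le j$, put
$$R_l(w)=\prod_{i\le n,\ i\notin\{i_1,\dots,i_l\}}(w-x_i),\qquad r_l=T_nR_l(z).$$
The inequality in (12) reads $|r_j|\le e^{\delta n}|r_0|$, which is trivial if $r_j=0$. If $r_l\ne0$, linearity gives
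$$r_{l-1}=(y_l-x_{i_l})\,r_l,\qquad y_l=T_n[wR_l](z)/r_l.$$
Here $y_l$ does not depend on $x_{i_1},\dots,x_{i_l}$.

Reveal the roots outside $I$ first, and then $x_{i_j},\dots,x_{i_1}$ in that order. On the event $\{I\subset J_n,\ r_j\ne0\}$, all $r_l$ are almost surely nonzero. By (15),
$$\mathbb E\big[\,|r_j/r_0|^{1/2};\ I\subset J_n,\ r_j\ne0\,\big]\le C_N^{\,j}.$$
So (12) fails with probability at most
$$e^{-\delta n/2}\sum_{j\le\epsilon n}\binom njC_N^{\,j}.$$
For small $\epsilon$ and large $n$ this is at most $e^{-\delta n/4}$. By the Borel–Cantelli lemma, $(P_n)$ is almost surely stable at $z$. By Fubini's theorem, it is almost surely stable at almost every $z$, and Proposition 8 applies.

The limit $v$ is deterministic, since it is the unique subharmonic function equal to $V$ a.e. For each fixed $z$, almost sure stability at $z$, Proposition 7 and Lemma 6 give $V(z)=v(z)$. So $V$ itself is subharmonic. ∎

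## 6. Explicit limits: proof of Corollary 4

**Part (a).** Here $U(w)=\bar U(|w|)$. Circles about the origin, approximated by polygons, give an upper bound in (1). The outward ray from $z$ meets every contour and gives the matching lower bound. Thus
$$V(z)=\inf_{r>|z|}\big[\bar U(r)-t\log(r-|z|)\big].$$
For $\varrho=|z|>0$ the infimum is attained at some $r$. The first-order condition says that $\alpha=tr/(r-\varrho)$ satisfies $\mu(|x|<r)\le\alpha\le\mu(|x|\le r)$. Note that $\varrho=r(1-t/\alpha)$.

At radii where $V$ is differentiable,
$$\Delta V(D(0,\varrho))=\varrho V'(\varrho)=\frac{t\varrho}{r-\varrho}=\alpha-t.$$
This is the Lebesgue measure of $\{\beta\in(t,1):q(\beta)(1-t/\beta)<\varrho\}$, which identifies $\Delta V$.

An arc $\Sigma$ of finite length meets only countably many circles $|x|=R$ in positive length. If $\mu$ charges no such circle, then $\mu(\Sigma\setminus\{0\})=0$. So $(*)$ holds and Theorem 2 applies.

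Conversely, let $\mu$ have compact support, and suppose that
$$\alpha_-:=\mu(|x|<R)<t<\mu(|x|\le R)=:\alpha_+$$
for some $R>0$. Then $V(0)=\bar U(R)-t\log R$. Take
$$P_n=w^{l}R_n-R^{l}R_n,\qquad l=\lfloor(\alpha_+-\alpha_-)n\rfloor,$$
where the zeros of the polynomial $R_n$ stay bounded and approximate the part of $\mu$ off the circle.

The normalized logarithms of the two terms converge to radial subharmonic functions. At radius $R$ both equal $\bar U(R)$, and their slopes in $\log r$ are $\alpha_+$ and $\alpha_-$ respectively. Apply Cauchy's estimate on a slightly smaller circle for the first term and on a slightly larger circle for the second. This gives $|Q_n|\le e^{n(V(0)-\eta)}$ near $0$ for some $\eta>0$ and all large $n$.

Suppose that the zero distribution of $Q_n$ converged to $d^{-1}\Delta V$. The zeros stay bounded by the Gauss–Lucas theorem, and the leading coefficient of $Q_n$ is $\binom n{k_n}/\prod\langle x_i\rangle$. So $\frac1n\log|Q_n|$ would have the same limit as for i.i.d. roots, namely $V$. This contradicts the bound near $0$.

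**Part (b).** We use the following observation, which is also needed in Section 7.

**Lemma 9.** In case (H), let $S\in C^1(\mathbb C)$ be real, $p=2\partial S$ and $\Phi=S+\psi(\cdot-z)$. Suppose that $|\nabla\Phi|\to\infty$ at infinity, that $\Phi$ is bounded below on $z+\sqrt\tau\,\mathbb R$, and that $\Phi\to-\infty$ at both ends of $i\sqrt\tau\,\mathbb R$. Then there is $w$ with
$$z=w+\tau p(w),\qquad\inf_{\gamma\in\Gamma_z}\max_\gamma\Phi=S(w)+\tfrac12\operatorname{Re}\big(\tau p(w)^2\big).$$

*Proof.* The minimax is finite, since every contour meets $z+\sqrt\tau\,\mathbb R$. It equals the minimax over paths joining two distant points on opposite ends of $i\sqrt\tau\,\mathbb R$, where $\Phi$ is strictly lower. The Palais–Smale condition holds because $|\nabla\Phi|\to\infty$. By the mountain pass theorem [AR], the minimax is a critical value. At a critical point $p(w)+(w-z)/\tau=0$, which gives both formulas. ∎

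In (b), $\mu=\pi^{-1}\bar\partial G$ has a bounded density, so Theorem 2 applies. The map $w\mapsto z=w+\tau G(w)$ is an orientation-preserving bi-Lipschitz homeomorphism of $\mathbb C$. Since $|\tau|L<1$, Lemma 9 applies to $S=U$ and gives
$$V(z)=U(w)+\tfrac12\operatorname{Re}\big(\tau G(w)^2\big).$$
Differentiating yields $2\partial V(z)=G(w)$. The identity $dz\wedge dG=dw\wedge dG$ then says that the pull-back of $\Delta V$ is $\mu$. ∎

## 7. Random matrices: proof of Theorem 3

By conditioning, we may assume that $(X_n)$ is deterministic.

### 7.1 Anti-concentration for minors

By Jacobi's identity, the entries of $\det(w-M)\,\wedge^j(w-M)^{-1}$ are, up to sign, the minors of $w-M$ of size $n-j$. They are polynomials in $w$, so a linear functional on polynomials can be applied entrywise.

**Lemma 10.** For every $\delta>0$ there are $\epsilon>0$ and $n_0$ with the following property. Let $n\ge n_0$, let $\ell$ be a linear functional on polynomials, and let $M=Y+\beta H_n$ with $Y$ deterministic and $|\beta|^2\ge\frac12$. With probability at least $1-e^{-\delta n/16}$,
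$$\big\|\ell\big(\det(w-M)\wedge^j(w-M)^{-1}\big)\big\|\le e^{\delta n}\,\big|\ell(\det(w-M))\big|\quad\text{for all }j\le\epsilon n.\tag{16}$$

*Proof.* Put $F=\ell(\det(w-M))$. For $|I|=|J|=j\ge1$, let $F_{IJ}$ be $\ell$ applied to the minor with rows $I$ and columns $J$ deleted. Put $\Lambda=I\cup J$, condition on the entries of $H_n$ outside $\Lambda\times\Lambda$, and let $\|\cdot\|_2$ be the conditional $L^2$ norm.

The function $F$ is affine in each row and in each column of $M$. It therefore has degree at most $2j$ in the standard Gaussian coordinates of the block. Its Hermite expansion gives
$$\mathbb E\|\nabla^jF\|_{\rm HS}^2\le j!\binom{2j}j\|F\|_2^2.$$

The matrix units form an orthonormal basis of the complexification of the space of Hermitian matrices. In this basis $\nabla^jF$ has $(j!)^2$ entries equal to $\pm(\beta/\sqrt n)^jF_{IJ}$, one for each pair of orderings of $I$ and $J$. Hence
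$$\|F_{IJ}\|_2^2\le\frac{(8n)^j}{j!}\,\|F\|_2^2.\tag{17}$$
If $\|F\|_2=0$, then $F_{IJ}=0$, and we read $F_{IJ}/F$ as $0$. Assume now that $\|F\|_2>0$.

Divide the block variables into $|\Lambda|$ groups according to the larger of their two indices. Each group lies in the union of one row and one column, so $F$ has degree at most $2$ in it. Let $W_l$ be the conditional expectation of $|F|^2$ given the first $l$ groups. Given the first $l-1$ groups, $W_l$ is a nonnegative Gaussian polynomial of degree at most $4$ with mean $W_{l-1}$.

The Carbery–Wright inequality [CW, Theorem 8] says that a nonzero polynomial $W$ of this kind satisfies $\mathbb P(W\le\eta\,\mathbb EW)\le C\eta^{1/4}$, with $C$ absolute. So $(W_{l-1}/W_l)^{1/8}$ has bounded conditional expectation. Iterating gives
$$\mathbb E\big(\|F\|_2/|F|\big)^{1/4}\le C^j.$$
By (17) and the Cauchy–Schwarz inequality, $\mathbb E|F_{IJ}/F|^{1/8}\le(Cn/j)^j$.

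The norm in (16) is at most $\sum_{I,J}|F_{IJ}|$. By subadditivity of $x^{1/8}$ and Markov's inequality, (16) fails with probability at most
$$e^{-\delta n/8}\sum_{1\le j\le\epsilon n}\binom nj^2(Cn/j)^j.$$
For small $\epsilon$ and large $n$ this is at most $e^{-\delta n/16}$. ∎

After conditioning on $H_n'$, the lemma applies to $M_n=X_n+Z_n(\kappa)$ for every $|\kappa|\le1$.

### 7.2 Convergence of eigenvalues and stability

Let $\operatorname{tr}$ be the trace of the von Neumann algebra, and put
$$L_\kappa(z)=\operatorname{tr}\log|\mathbf x+\mathbf z_\kappa-z|.$$
The Brown measure of $\mathbf x+\mathbf z_\kappa$ is the probability measure $\Delta L_\kappa$. We prove convergence of the eigenvalues by Girko's Hermitization. For $|\kappa|<1$ this convergence is due to Śniady [Ś].

By almost sure asymptotic freeness [MS, Chapter 4], the singular value distribution of $M_n-z$ converges, together with its second moment, to the distribution of $|\mathbf x+\mathbf z_\kappa-z|$.

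Apply Lemma 10 with $\ell$ equal to evaluation at $z$, noting that $\det(z-M_n)\ne0$ almost surely. Almost surely, for large $n$ and all $j\le\epsilon n$, the product of the $j$ smallest singular values of $M_n-z$ is at least $e^{-\delta n}$. Since $\delta$ is arbitrary, the logarithm is uniformly integrable for the singular value distributions. Thus
$$\tfrac1n\log|\det(z-M_n)|\to L_\kappa(z)\quad\text{almost surely}.$$

The second moment bound shows that these functions are locally uniformly bounded above. By Fubini's theorem and (P1), the convergence holds almost surely in $L^1_{\rm loc}$. Hence the eigenvalue distribution converges to $\Delta L_\kappa$. This also proves Theorem 3 when $\kappa_0=\kappa_1$.

Now let $\tau=\kappa_1-\kappa_0\ne0$, and let $P_n$ be the normalized characteristic polynomial of $M_n=X_n+Z_n(\kappa_0)$. By the convergence just proved, $U-L_{\kappa_0}$ is constant.

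Apply Lemma 10 with $\ell(f)=T_nf(z)$. Triangularizing $M_n$ shows that the eigenvalues of the matrix in (16) are the numbers $\ell\big(\prod_{i\notin I}(w-x_i)\big)$ with $|I|=j$. So (16) implies (12) with $J_n=\{1,\dots,n\}$. By the Borel–Cantelli lemma, Fubini's theorem and Proposition 8, $(P_n)$ follows the flow almost surely.

It remains to prove that
$$\inf_{\gamma\in\Gamma_z}\max_{w\in\gamma}\big[L_{\kappa_0}(w)+\psi(w-z)\big]=L_{\kappa_1}(z).\tag{18}$$

### 7.3 Identification of the limit

We use a regularized form of the Hamilton–Jacobi equation that underlies the predictions of [HH, HHJK]. Fix $\eta>0$. For $s\in[0,1]$, put $\kappa_s=\kappa_0+s\tau$ and
$$Y=X_n+Z_n(\kappa_s)-z,\qquad f_n(s,z)=\frac1{2n}\operatorname{Tr}\log(Y^*Y+\eta^2).$$
By asymptotic freeness, $f_n$ converges almost surely and in $L^1$ to
$$S(s,z)=\tfrac12\operatorname{tr}\log\big(|\mathbf x+\mathbf z_{\kappa_s}-z|^2+\eta^2\big).$$

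Each derivative of $f_n$ in $z,\bar z$ of positive order is bounded by a constant depending only on $\eta$ and the order. Indeed, it is a combination of normalized traces of products of blocks of the resolvent of $\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$ at $i\eta$. So these derivatives also converge to those of $S$.

Put $R=(Y^*Y+\eta^2)^{-1}Y^*$. The Wirtinger derivatives of $f_n$ satisfy
$$\partial_{Y_{ij}}f_n=\frac{R_{ji}}{2n},\qquad\partial_{Y_{ji}}\partial_{Y_{ij}}f_n=-\frac{R_{ii}R_{jj}}{2n},\qquad\partial_zf_n=-\frac{\operatorname{Tr}R}{2n}.$$
For $Z=Z_n(\kappa_s)$ we have $\mathbb EZ_{ij}Z_{kl}=\frac{\kappa_s}n\delta_{il}\delta_{jk}$, while $\mathbb EZ_{ij}\overline{Z_{kl}}$ does not depend on $s$. Gaussian interpolation gives
$$\partial_s\mathbb Ef_n=\operatorname{Re}\Big[\frac\tau n\sum_{i,j}\mathbb E\,\partial_{Y_{ji}}\partial_{Y_{ij}}f_n\Big]=-2\operatorname{Re}\big[\tau\,\mathbb E(\partial_zf_n)^2\big].$$
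Pass to the limit in the integrated form of this equation. With $p=2\partial_zS$, we find that $S$ and $p$ are $C^1$ in $(s,z)$ and
$$\partial_sS=-\tfrac12\operatorname{Re}(\tau p^2).$$

Differentiating in $z$ gives $\partial_sp+\tau p\,\partial_zp+\overline{\tau p}\,\partial_{\bar z}p=0$. So $p$ is constant along solutions of $\dot z=\tau p$, and along them $\frac d{ds}S=\frac12\operatorname{Re}(\tau p^2)$. Hence, for every $w$,
$$S\big(1,w+\tau p(0,w)\big)=S(0,w)+\tfrac12\operatorname{Re}\big(\tau p(0,w)^2\big).$$

The gradient of $S(0,\cdot)$ is bounded, so Lemma 9 applies. Together with the last identity it gives
$$\inf_{\gamma\in\Gamma_z}\max_{w\in\gamma}\big[S(0,w)+\psi(w-z)\big]=S(1,z).$$

Finally let $\eta\downarrow0$. Then $S(s,\cdot)$ decreases to $L_{\kappa_s}$. On each contour the maxima decrease to the maximum of the limit, because the functions are continuous and tend to $-\infty$ on the tails uniformly in $\eta\le1$. Interchanging the infima over $\eta$ and $\gamma$ proves (18), and with it Theorem 3. ∎

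## References

[A] T. Assiotis, *On the heat flow conjecture for random matrices*, arXiv:2608.05185.

[AMTV] J. Azzam, M. Mourgoglou, X. Tolsa, A. Volberg, *On a two-phase problem for harmonic measure in general domains*, Amer. J. Math. 141 (2019); arXiv:1609.06133.

[AR] A. Ambrosetti, P. Rabinowitz, *Dual variational methods in critical point theory and applications*, J. Funct. Anal. 14 (1973).

[B] C. J. Bishop, *A characterization of Poissonian domains*, Ark. Mat. 29 (1991), 1–24.

[BHS] R. Bøgvad, C. Hägg, B. Shapiro, *Rodrigues' descendants of a polynomial and Boutroux curves*, Constr. Approx. 59 (2024).

[CW] A. Carbery, J. Wright, *Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$*, Math. Res. Lett. 8 (2001).

[ES] A. Eremenko, M. Sodin, *The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory*, St. Petersburg Math. J. 3 (1992).

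[FY] R. Feng, D. Yao, *Zeros of repeated derivatives of random polynomials*, Anal. PDE 12 (2019).

[HH] B. Hall, C.-W. Ho, *The heat flow conjecture for polynomials and random matrices*, Lett. Math. Phys. 115 (2025).

[HHJK] B. Hall, C.-W. Ho, J. Jalowy, Z. Kabluchko, *Zeros of random polynomials undergoing the heat flow*, Electron. J. Probab. 30 (2025).

[HJK] A. Höfert, J. Jalowy, Z. Kabluchko, *Zeros of polynomial powers under the heat flow*, arXiv:2512.17808.

[HK] J. Hoskins, Z. Kabluchko, *Dynamics of zeroes under repeated differentiation*, Exp. Math. 32 (2023).

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

[HP] B. Hall, D. Perales, *Repeated differentiation of deterministic polynomials with asymptotically radial root distributions*, arXiv:2607.16954.

[J] J. Jalowy, *Heat flow and repeated differentiation of polynomials with i.i.d. roots*, arXiv:2609.24867.

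[JKM] J. Jalowy, Z. Kabluchko, A. Marynych, *Zeros and exponential profiles of polynomials I*, arXiv:2504.11593.

[MS] J. Mingo, R. Speicher, *Free Probability and Random Matrices*, Springer, 2017.

[NV] J. Najnudel, T. Vu, *Root dynamics of differentiated polynomials with rotationally invariant structure*, arXiv:2607.05054.

[O] S. O'Rourke, *Repeated differentiation of random polynomials with i.i.d. rotationally invariant roots*, arXiv:2609.23909.

[OS] S. O'Rourke, S. Steinerberger, *A nonlocal transport equation modeling complex roots of polynomials under differentiation*, Proc. Amer. Math. Soc. 149 (2021).

[R] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge, 1995.

[Ś] P. Śniady, *Random regularization of Brown spectral measure*, J. Funct. Anal. 193 (2002).

[ST] E. Saff, V. Totik, *Logarithmic Potentials with External Fields*, Springer, 1997.

[Z] H. Zhu, *Convergence for small-order derivatives of random polynomials with independent roots*, arXiv:2609.15984.
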